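\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bG}{\mathbf G}
\newcommand{\bF}{\mathbf F}
\newcommand{\ep}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The theta divisor of a random stable bundle]{The Quillen metric and the theta divisor of a random stable bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A general stable bundle $E$ of rank $r$ and degree zero on a compact Riemann surface $X$ of genus $g\geq 2$ has a theta divisor in the Jacobian of $X$. We choose $E$ at random, according to the K\"ahler volume of the moduli space, and prove the following as $r\to\infty$:
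\begin{enumerate}
\item Magnified by $\sqrt r$, the theta divisor converges in law to a random hypersurface of $\C^g$ that depends only on $g$. It is the local limit of Gaussian determinantal hypersurfaces, and each complex line meets it in a Ginibre point process.
\item The smallest singular values of the Dirac operator of $E$ have the statistics of the chiral Gaussian unitary ensemble.
\item Along the isomonodromic deformation of $E$, the theta divisor equidistributes to the Weil--Petersson form.
\end{enumerate}
The main tool is Quillen's curvature formula, combined with integration by parts on the moduli space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a closed hyperbolic Riemann surface $X$ of genus $g$, together with a theta characteristic $K_X^{1/2}$. Write $\M$ for the K\"ahler manifold of stable bundles on $X$ with rank $r$ and degree zero. The bundles with $H^0(X,E\otimes K_X^{1/2})\neq0$ form a divisor $\Theta\subset\M$. The canonical section $\theta$ of $\mathcal O(\Theta)$ has Quillen norm $\|\theta\|^2=\det D^*D$, where $D$ is the Dolbeault operator of $E\otimes K_X^{1/2}$ \cite{Qu}.

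A bundle outside $\Theta$ has two distinguished holomorphic connections: the unitary one of \cite{NS}, and the canonical one given by its Szeg\H{o} kernel. The main theorem of Biswas and Hurtubise \cite{BH} amounts to the following:

\textit{The difference of these two connections, viewed as a one-form on $\M\setminus\Theta$, is a constant multiple of $\partial\log\|\theta\|^2$.}

So $\Theta$ is the polar locus of the canonical connection. Pulling it back by $L\mapsto E\otimes L$ gives the theta divisor $\Theta_E\subset\mathrm{Pic}^0(X)$ of a general bundle $E$; see \cite{Be} for a survey. Our aim is to find out what $\Theta_E$ looks like when $r$ is large.

We choose $E$ at random according to the normalized volume of $\M$, which is the Atiyah--Bott--Goldman measure. Put
$$\kappa=(g-1)r.$$
Take an orthonormal basis $\alpha_1,\dots,\alpha_g$ of harmonic $(0,1)$-forms; the norms are fixed in Section \ref{s2.1}. For $\zeta\in\C^g$, let $L_\zeta$ be the line bundle with Dolbeault operator $\bar\partial+\kappa^{-1/2}\sum\zeta_p\alpha_p$. The pullback of $\Theta_E$ by $\zeta\mapsto L_\zeta$ is the magnified theta divisor $\widetilde\Theta_E\subset\C^g$.

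To describe its limit, let $0<y_1<y_2<\cdots$ be random numbers such that the $4y_j^2$ form the Bessel point process of order zero. Let $\mathbb G_1,\dots,\mathbb G_g$ be infinite matrices of standard complex Gaussian variables, all independent of each other and of the $y_j$. Define a random entire function by the sum of principal minors
\begin{equation}\label{Xi}
\Xi(\zeta)=\sum_{I\subset\mathbb N\ \mathrm{finite}}\frac{\det(\zeta_1\mathbb G_1+\dots+\zeta_g\mathbb G_g)_I}{\prod_{i\in I}y_i}.
\end{equation}
Divisors are regarded as currents, with the weak topology. Here is the main theorem (see Theorem \ref{main}):

\begin{theorem}\label{t1}
As $r\to\infty$, the divisor $\widetilde\Theta_E$ converges in law to the zero divisor of $\Xi$. Its intersection with any fixed complex affine line converges in law to the Ginibre process, the determinantal point process with kernel
$$\pi^{-1}\exp(z\bar w-|z|^2/2-|w|^2/2).$$
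\end{theorem}

The function $\Xi$ is also the limit of $\det(1+m^{-1/2}A_0^{-1}\sum\zeta_pA_p)$ for independent Gaussian $m\times m$ matrices $A_p$. Thus the local geometry of $\Theta_E$ forgets $X$, and retains only the fact that $\theta$ is a determinant. The proof also gives the following (see Theorem \ref{bessel} and Corollary \ref{conn}):

\begin{theorem}\label{t2}
Let $\mu_1\leq\mu_2\leq\cdots$ be the singular values of $D$. The sequence $(\kappa\mu_j)$ converges in law to $(y_j)$. The one-form measuring the difference between the two connections satisfies
$$\kappa^{-2}\,\big|\partial\log\|\theta\|^2\big|^2\longrightarrow\textstyle\sum_jy_j^{-2}\quad\text{in law}.$$
\end{theorem}

Now keep the unitary monodromy $\rho$ of $E$ fixed and let $X$ vary. The zeros of $\theta$ form a divisor $\Theta_\rho$ in Teichm\"uller space, the zero divisor of the isomonodromic tau function. Normalize the Weil--Petersson form $\omega_{WP}$ to represent the first Miller--Morita--Mumford class. We obtain the following (see Proposition \ref{family}):

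\begin{proposition}\label{t3}
The currents $r^{-1}[\Theta_\rho]$ converge in probability to $\omega_{WP}/24$.
\end{proposition}

We do not prove the microscopic analogue of Theorem \ref{t1} in the Teichm\"uller directions.

The function $\Xi$ was obtained by Vianna \cite{Vi} as a limit for matrices with independent entries. The expansion in orthogonal minors that we use in Lemma \ref{haar} appears there as well. Ginibre universality for such matrices is due to Maltsev and Osman \cite{MO}. Physicists predict random matrix behavior for small Dirac eigenvalues \cite{VZ}, in particular in large rank \cite{NN}. For operators on hyperbolic surfaces, smoothed number variances were compared with random matrix theory in \cite{Na}, \cite{MM}. Integration by parts as a route to universality is developed, for the sine and Airy processes, in \cite{BoH}.

Our model has no independent entries. Their role is played by the tangent space of $\M$, which acts on almost holomorphic spinors like a full space of matrices (Section \ref{s2}). To prove this we need a norm estimate for random representations. It comes from Magee's work \cite{Ma1}, \cite{Ma2} and the polynomial method of \cite{CGTV}, \cite{CGV}, \cite{MPV}. Quillen's formula then determines the density of small singular values and the size of the perturbation along the Jacobian (Section \ref{s3}). Section \ref{s4} writes $\widetilde\Theta_E$ as a finite determinant and finds the law of its constant term. It is remarked in \cite{BH} that the determinant line controls more than one would expect, and these arguments give another instance of this.

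\section{Flat bundles of large rank}\label{s2}

\subsection{Dirac operators on the moduli space}\label{s2.1}

Write $X=\Gamma\backslash\mathbb H$. We integrate against the hyperbolic area normalized to have mass one. Forms of type $(0,1)$ are normed so that $\bar\partial^*\bar\partial$ is the Laplacian on functions. Each $E\in\M$ carries its unitary flat connection, and the fibers of $\End E$ carry the Hilbert--Schmidt norm. The operator $D$ goes from $H_+=L^2(E\otimes K_X^{1/2})$ to $H_-=L^2(E\otimes K_X^{1/2}\otimes\overline{K}_X)$. For $s\in H_+$, $t\in H_-$ and $0<\lambda\leq1$, put
$$[s]_\lambda=\|s\|+\lambda^{-1}\|Ds\|,\qquad [t]_\lambda=\|t\|+\lambda^{-1}\|D^*t\|.$$
For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. Constants $C$ and small exponents $c>0$ do not depend on $r$, which is always large.

Let $\{e_a\}$ be an orthonormal basis of $T_E\M$, the space of harmonic $(0,1)$-forms with values in $\End E$. It has $(g-1)r^2+1$ elements, which act by multiplication from $H_+$ to $H_-$. Elliptic and Sobolev estimates can be proved in local parallel frames, so their constants are independent of $E$ and $r$. In particular, a harmonic form $\xi$ satisfies the first estimate below, and the other two follow from it:
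\begin{equation}\label{harm}
\begin{gathered}
\|\xi\|_{L^\infty}\leq C\|\xi\|_{L^2},\qquad \sum_a|\ip{e_as}{t}|^2\leq C\|s\|^2\|t\|^2,\\
\sum_a(e_a^*e_a+e_ae_a^*)\leq Cr\quad\text{pointwise}.
\end{gathered}
\end{equation}
Let $\Lambda$ be $(1+D^*D)^{1/2}$ on $H_+$ and $(1+DD^*)^{1/2}$ on $H_-$. Since $\Lambda^{-3/2}$ maps $L^2$ to $L^\infty$, every $\End E$-valued function or form $\eta$ satisfies
\begin{equation}\label{sob}
\|\eta\Lambda^{-3/2}\|_2\leq C\|\eta\|_{L^2};\qquad\text{in particular}\quad\Tr\Lambda^{-3}\leq Cr.
\end{equation}

We lift paths in $\M$ to paths of flat connections on a fixed Hermitian bundle, in such a way that $\dot D$ is harmonic. Let $P=1-\bar\partial\Delta^{-1}\bar\partial^*$ be the harmonic projection for $\End E$. The Levi-Civita connection of $\M$ is ordinary differentiation followed by $P$ (compare \cite{TZ}). Consider a $(1,0)$-form $\beta(\xi)=\Tr(\xi\mathcal T)$ on $\M$, where $\mathcal T$ is a gauge covariant family of trace class operators. Differentiating $P$ gives
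\begin{equation}\label{der}
(\nabla_{\bar\eta}\beta)(\xi)=\Tr(\xi\,\partial_{\bar\eta}\mathcal T)-\Tr((\bar\partial\varphi)\mathcal T),\qquad\varphi=\Delta^{-1}(\mathrm{ad}\,\eta)^*\xi.
\end{equation}
Here $\bar\partial\varphi=D\varphi-\varphi D$, while $\partial_{\bar\eta}D=0$ and $\partial_{\bar\eta}D^*=\eta^*$.

Put $F_\ep=\log\det(D^*D+\ep^2)$, with zeta regularization, so that $F_0=\log\|\theta\|^2$. In our normalization Quillen's formula \cite{Qu} reads
\begin{equation}\label{quillen}
\partial\bar\partial F_0(\xi,\bar\eta)=-(g-1)\ip\xi\eta\qquad\text{on }\M\setminus\Theta.
\end{equation}
For $\ep>1/2$, Selberg's trace formula gives
\begin{equation}\label{selberg}
F_\ep=r\,f_g(\ep)-\sum_\gamma\frac{\pm\tr\rho(\gamma)\,e^{-\ep\ell_\gamma}}{2m_\gamma\sinh(\ell_\gamma/2)}.
\end{equation}
The sum is over oriented closed geodesics, of length $\ell_\gamma$ and multiplicity $m_\gamma$. The signs come from $K_X^{1/2}$, and the function $f_g$ depends only on $g$. It follows that $|dF_1|\leq C\sqrt r$.

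\subsection{Norms in a random representation}

Write $\mathrm{reg}$ for the regular representation of $\Gamma$, and put $c_0=1/200$.

\begin{proposition}\label{strong}
Let $Q\in M_N(\C)\otimes\C[\Gamma]$ have norm at most one in every unitary representation. Assume that $N$ and the lengths of the words in $Q$ are at most $r^{c_0}$. Then
$$\mathbb P\big(\|\rho(Q)\|>\|\mathrm{reg}(Q)\|+r^{-c_0}\big)\leq Cr^{-1/2}.$$
\end{proposition}

\begin{proof}
The representation $\rho$ is the product of a random $\mathrm{SU}(r)$ representation and an independent character. Absorbing the character into $Q$ does not change $\|\mathrm{reg}(Q)\|$. So it is enough to work with the expectation $\E_n$ for $\mathrm{SU}(n)$.

Let $\pi$ run over the irreducible representations of $\mathrm{SU}(n)$, with dimension $d_\pi$ and character $\chi_\pi$. For each $s>0$ we have $\sum d_\pi^{-s}\to1$ as $n\to\infty$ \cite{GLM}. Put $Z_n=\sum d_\pi^{2-2g}$. For a word $w$ in the standard generators $a_i,b_i$, we have
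\begin{equation}\label{char}
Z_n\E_n\tr\rho(w)=\sum_\pi d_\pi I_\pi,\qquad I_\pi=\int_{\mathrm{SU}(n)^{2g}}\tr(w)\,\chi_\pi\Big(\prod_i[a_i,b_i]\Big),
\end{equation}
provided the sum converges absolutely \cite{Se}, \cite{Ma1}. Suppose that $w$ has length at most $q$.

\emph{Large representations.} Expand $\tr w$ into at most $n^q$ monomials in matrix entries. Each monomial contributes $\tr(M_1\cdots M_g)$ to $I_\pi$, where every factor has the form
$$M=\iint f(a)f'(b)\,\pi([a,b])\,da\,db.$$
Here $|f|,|f'|\leq1$, and $f$ is a coefficient of a representation of dimension at most $n^q$.

The map $\Psi(S)=\int f(a)\pi(a)S\pi(a)^{-1}da$ is a Hilbert--Schmidt contraction of $\End V_\pi$ that preserves isotypic components. The multiplicity of $\pi'$ in $\End V_\pi$ is at most $d_{\pi'}$. Hence $\Psi$ is supported on an invariant subspace $\mathcal V$ of dimension at most $n^{2q}$. For every orthonormal basis $S_i$ of $\mathcal V$, Schur's lemma gives $\sum S_iS_i^*=\dim\mathcal V/d_\pi$. So unit vectors of $\mathcal V$ have operator norm at most $n^qd_\pi^{-1/2}$. Now
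$$M=\sum_i\Psi(S_i)\int f'(b)\ip{\pi(b)}{S_i}\pi(b)^{-1}db,$$
and by the Plancherel formula each integral has Hilbert--Schmidt norm at most $d_\pi^{-1}$. Thus $\|M\|_2\leq n^{3q}d_\pi^{-3/2}$. Since $\|M\|\leq1$ and $g\geq2$, we get
$$d_\pi|I_\pi|\leq n^{7q}d_\pi^{-2}.$$

Call $\sum m_i\min(i,n-i)$ the size of the highest weight $\sum m_i\omega_i$. Let $B=100q$ and $n\geq4B^2$. The dimension increases with each $m_i$. If the size exceeds $B$, then by dualizing and decreasing the $m_i$ we reach either one column of length between $B/2$ and $n/2$, or a diagram with between $B/2$ and $B$ boxes. In both cases the hook formula gives $d_\pi\geq(n/2B)^{B/2}\geq n^{25q}$. These representations therefore contribute at most $Cn^{-18q}$ to \eqref{char}.

\emph{Small representations.} The remaining $\pi$ are indexed by pairs of partitions with $|\mu|+|\nu|\leq B$. By \cite{Ko},
$$\chi_{\mu,\nu}(x)=\sum_\lambda(-1)^{|\lambda|}s_{\mu/\lambda}(x)\,s_{\nu/\lambda'}(x^{-1}),$$
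where the prime denotes transposition. This is a polynomial in the $\tr x^j$ that does not depend on $n$. Changing the signs of all these traces turns it into $(-1)^{|\mu|+|\nu|}\chi_{\mu',\nu'}$.

Each generator occurs at most $l=q+2B$ times in the integrand of $I_\pi$, so we may integrate over $\mathrm U(n)$ instead. By the Weingarten formula, the integral of a product of $k$ traces of words is then a rational function of $n$ with denominator $\prod_{|j|<l}(n+j)^{2gl}$, and it has parity $(-1)^k$ in $n$ (see \cite{MP}). Consequently the truncated sum \eqref{char}, divided by $n$, is an even rational function of $n$. Magee's theorem \cite{Ma2} says that $\E_n\tr\rho(w)=O(1)$ if $w\neq1$ in $\Gamma$. So the value of this rational function at infinity is $1$ if $w=1$ in $\Gamma$, and $0$ otherwise.

\emph{Interpolation.} Let $f\in\C[\Gamma]$ be supported on words of length at most $q$, with norm at most one in every unitary representation. Its $\ell^1$ norm is at most $C^q$. For $n\geq n_0=Cq^4$ we have shown that
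$$Z_n\E_n\,n^{-1}\tr\rho(f)=p_1(n^{-2})/p_2(n^{-2})+O(n^{-2}).$$
Here $p_2(x)=\prod_{j=1}^l(1-j^2x)^{2gl}$ lies in $[1/2,1]$ for $0\leq x\leq n_0^{-2}$. The polynomial $p_1$ has degree $d\leq Cq^2$, and $p_1(0)$ is the coefficient $f(1)$.

The polynomial $p_1$ is bounded by $C$ at the points $n^{-2}$, whose spacing is at most $2n_0^{-3}$. Markov's inequality gives $\sup|p_1'|\leq2d^2n_0^2\sup|p_1|$ on $[0,n_0^{-2}]$. Taking $n_0\geq8d^2$, we deduce $\sup|p_1|\leq C$, and then $\sup|p_1'|\leq Cq^{12}$. Hence
$$|Z_n\E_n\,n^{-1}\tr\rho(f)-f(1)|\leq Cq^{12}n^{-2}.$$

Finally, put $x_0=\|\mathrm{reg}(Q)\|^2$. A Bernstein polynomial of a step function gives a polynomial $u:[0,1]\to[0,1]$ of degree $\lceil r^{5c_0}\rceil$, with $u\leq r^{-2}$ on $[0,x_0]$ and $u\geq1/2$ on $[x_0+r^{-2c_0},1]$. Apply the last estimate to the normalized matrix trace $f$ of $u(Q^*Q)$. The probability in question is at most $CNr\cdot r^{72c_0-2}$.
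\end{proof}

For $\gamma\neq1$, suitable averages of conjugates of $\gamma$ have arbitrarily small norm in the regular representation; this is Powers' averaging property \cite{dH}. Proposition \ref{strong} therefore implies that
\begin{equation}\label{weak}
r^{-1}\tr\rho(\gamma)\longrightarrow0\quad\text{in probability}.
\end{equation}

\begin{lemma}\label{gaplemma}
With probability tending to one,
\begin{equation}\label{gap}
\|\varphi\|_{L^2}\leq C\|\bar\partial\varphi\|_{L^2}\quad\text{for all sections $\varphi\perp\mathrm{Id}$ of $\End E$}.
\end{equation}
\end{lemma}

\begin{proof}
We may again use $\mathrm{SU}(r)$. Integrating out the $b_i$ in Sengupta's formula \cite{Se} shows that, up to conjugation, $(\rho(a_1),\dots,\rho(a_g))$ has Haar density
$$Z_r^{-1}\sum_\pi d_\pi^{1-g}\chi_\pi(a_1\cdots a_g)\prod_i\overline{\chi_\pi(a_i)}.$$
By Cauchy--Schwarz, the term for $\pi$ has $L^1$ norm at most $d_\pi^{1-g}$. So the density tends to $1$ in $L^1$. For two Haar unitaries, the average of the conjugations by $a_1^{\pm1},a_2^{\pm1}$ has norm $\sqrt3/2+o(1)$ on traceless matrices, in probability \cite{Ha}. The Poincar\'e inequality on a fixed large disc in $\mathbb H$ converts this into \eqref{gap} for traceless $\varphi$. For scalar $\varphi$, use the spectral gap of $X$.
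\end{proof}

\subsection{Almost holomorphic spinors}

We start on the universal cover, with trivial coefficients.

\begin{lemma}\label{plane}
Let $a$ be a smooth function on $X$ with mean zero, and let $\alpha$ be a unit harmonic $(0,1)$-form. Spinors $s,s'$ and $t$ on $\mathbb H$ satisfy
$$|\ip{as}{s'}|\leq C\sqrt\lambda\,\|a\|_{L^\infty}[s]_\lambda[s']_\lambda,\qquad|\ip{\alpha s}{t}|\leq C\sqrt\lambda\,[s]_\lambda[t]_\lambda.$$
The first estimate also holds in $H_-$.
\end{lemma}

\begin{proof}
In the upper half-plane, both $H_\pm$ are identified with $L^2(dx\,dy/y)$. The operators $U=y\partial_x$ and $V=y\partial_y$ are skew-adjoint, $[V,U]=U$, and $D=U+iV$. Hence
$$\|Us\|^2+\|Vs\|^2\leq\|Ds\|^2+|\ip{Ds}{s}|\leq\lambda[s]_\lambda^2.$$
The same holds for $t$, with $D^*$ in place of $D$.

Solve $a=y^2(f_{xx}+f_{yy})$ on $X$, with $f$ and its gradient bounded by $C\|a\|_{L^\infty}$. Then $a=U(Uf)+V(Vf-f)$, and integration by parts gives the first estimate. The form $\alpha$ acts as multiplication by a bounded function $\tilde\alpha=2y\bar\omega$, where $\omega$ is holomorphic. Since $\tilde\alpha=i(U-iV)\tilde\alpha$, the second estimate follows in the same way.
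\end{proof}

\begin{proposition}\label{cov}
There is a compactly supported Lipschitz function $\chi:\M\to[0,1]$, with $|d\chi|\leq r^{1/4}$ and $\mathbb P(\chi=1)\to1$, which has the following property. On its support \eqref{gap} holds, and for $r^{-1}\leq\lambda\leq1$,
\begin{equation}\label{iso}
\Big|\sum_a\ip{e_as}{t}\overline{\ip{e_as'}{t'}}-\ip s{s'}\ip{t'}t\Big|\leq C\lambda^c[s]_\lambda[s']_\lambda[t]_\lambda[t']_\lambda.
\end{equation}
\end{proposition}

\begin{proof}
We transfer Lemma \ref{plane} to $E$ by finite rank approximation, in the manner of \cite{HM}. Let $a_1,a_2,\dots$ now denote the nonconstant normalized Laplace eigenfunctions of $X$, so that $\|a_j\|_{L^\infty}\leq Cj$. Put $c_1=c_0/3$, and consider integers $j,T\leq r^{c_1}$.

The operator $\Phi_T=\sin(T|D|)/(T|D|)$ moves supports by at most $T$, and $[\Phi_Ts]_{1/T}\leq2\|s\|$. On $\mathbb H$, Lemma \ref{plane} gives
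\begin{equation}\label{filter}
\|\Phi_Ta_j\Phi_T\|\leq CjT^{-1/2}.
\end{equation}
Divide $X$ into $O(T^2)$ triangles of bounded shape and diameter at most $1/T$. On each triangle fix a unit section of $K_X^{1/2}$ with bounded derivative. Let $\Pi$ project onto the spinors that, on each triangle, are this section times a parallel section of $E$. The Poincar\'e inequality gives $\|(1-\Pi)\Phi_T\|\leq C/T$.

The operator $\Pi\Phi_Ta_j\Phi_T\Pi/\|a_j\|_{L^\infty}$ equals $\rho(Q)$, where $Q$ has matrix size $O(T^2)$ and word length $O(T)$. The same $Q$ serves for all unitary representations, including the regular one. By Proposition \ref{strong} and a union bound, \eqref{filter} holds on $E$ for all these $j$ and $T$, with probability tending to one. The same is true on $H_-$. Let $\mathcal G$ be the set where these estimates and \eqref{gap} hold.

For $r^{-c_1}\leq\lambda\leq1$, take $T=\lceil\lambda^{-1/2}\rceil$. As $\|s-\Phi_Ts\|\leq T\|Ds\|$, on $\mathcal G$ we obtain $|\ip{a_js}{s'}|\leq Cj\lambda^{1/4}[s]_\lambda[s']_\lambda$. We use this for $j\leq\lambda^{-1/7}$. For larger $j$ we use that the pointwise product $\ip s{s'}_x$ is bounded by $C[s]_1[s']_1$ in $W^{1,3/2}\subset H^{1/2}$. Together these give
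\begin{equation}\label{que}
\big\|\ip s{s'}_x-\ip s{s'}\big\|_{L^2(X)}\leq C\lambda^{1/28}[s]_\lambda[s']_\lambda,
\end{equation}
and likewise in $H_-$.

By \eqref{harm}, a path of length $r^{-c_1}$ in $\M$ changes the connection by $O(r^{-c_1})$ uniformly. So \eqref{gap} and \eqref{que} persist along it, with larger constants. Take $\chi=\max(0,1-r^{c_1}\mathrm{dist}(\cdot,\mathcal G))$. Its support is compact, because \eqref{gap} is a closed condition that excludes reducible representations. Since $[s]_\lambda$ increases as $\lambda$ decreases, \eqref{que} extends to $\lambda\geq r^{-1}$ with a smaller exponent.

The sum in \eqref{iso} is the inner product of $P(t'\otimes s'^*)$ with $P(t\otimes s^*)$. Without $P$, the required estimate is a consequence of \eqref{que}. Moreover,
$$\ip{\bar\partial\varphi}{t\otimes s^*}=\ip{\varphi s}{D^*t}-\ip{\varphi Ds}{t}.$$
So \eqref{gap} and the embedding $H^1\subset L^4$ yield
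\begin{equation}\label{proj}
\|(1-P)(t\otimes s^*)\|_{L^2}\leq C\lambda[s]_\lambda[t]_\lambda.
\end{equation}
This proves \eqref{iso}.
\end{proof}

\section{Two consequences of the curvature formula}\label{s3}

\subsection{The density of small singular values}

Fix a unit harmonic $(0,1)$-form $\alpha$. The parameters $K$ and $\ep$ are always related by $K=\kappa\ep$. Put $G=(D^*D+\ep^2)^{-1}$ and $G'=(DD^*+\ep^2)^{-1}$, and define
$$J_K=\kappa^{-1/2}\ep\,G'^{1/2}\alpha\,G^{1/2},\qquad h=h(K,\tau)=\log\det(1+\tau J_K^*J_K)$$
for $\tau\geq0$. We treat two operators together, indexed by $k=1,2$:
$$\bD=D\quad(k=1),\qquad\bD=\begin{pmatrix}D&z\alpha\\0&D\end{pmatrix}\quad(k=2),\qquad z=\sqrt{\tau/\kappa}.$$
The second one belongs to an extension of $E$ by itself. For $z\leq1$, the estimates \eqref{sob} hold for $\bD$ too. Define $\bG=\bG_\ep$ and $\bG'$ from $\bD$ as above, and put
$$\widehat\bG=\bG_\ep-\bG_1,\qquad\sigma_k=\frac{\ep}{k\kappa}\Tr\widehat\bG.$$

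For $k=2$, Schur's formula gives the diagonal blocks
$$\bG^{22}=G^{1/2}(1+\tau J_K^*J_K)^{-1}G^{1/2},\qquad\bG^{11}=G+z^2D^*G'\alpha\,\bG^{22}\alpha^*G'D.$$
Each of them differs from $G$ by at most $h/\ep^2$ in trace norm. The same holds for the diagonal blocks of $\bG'$ and $G'$. Differentiating the Schur complement shows that $\partial h/\partial(\ep^2)=\Tr(\bG^{11}+\bG^{22}-2G)$. At $\ep=1$ we have $h\leq Cr$. Therefore
\begin{equation}\label{flow}
\partial_Kh=4(\sigma_2-\sigma_1)+O(\ep),\qquad\sigma_2\leq\sigma_1+h/K+C\ep.
\end{equation}

From now on, $1\leq K\leq\ep_1\kappa$ and $\tau\leq K$, where $\ep_1$ is a small constant. In particular $z\leq\sqrt\ep$. Set $\bF_\ep=F_\ep$ if $k=1$, and $\bF_\ep=2F_\ep+h$ if $k=2$.

\begin{lemma}\label{hess}
The complex Hessian of $\bF_\ep$ on $\M$ is
$$\mathcal H=\mathcal K-k(g-1)\mathrm{Id}+\mathcal R,\qquad\mathcal K(\xi,\bar\eta)=\ep^2\Tr(\xi\bG\eta^*\bG'),$$
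where $\mathcal R$ vanishes on scalar-valued forms. On the support of $\chi$,
$$0\leq\mathcal K\leq C\ep^{-2},\qquad\|\mathcal R\|_2^2\leq Cr^2\ep(1+\sigma_k),\qquad|d\bF_\ep|^2\leq Cr^2(1+\sigma_k).$$
\end{lemma}

\begin{proof}
By continuity we may assume that $D$ is invertible. The derivative of $\bF_\ep$ in $\ep^2$ is a regularized trace of $\bG$, whose variation along $\xi$ is $-\Tr(\xi\bG^2\bD^*)$. Integration gives
\begin{equation}\label{first}
\partial(\bF_\ep-\bF_{\ep'})(\xi)=\Tr\big(\xi(\bG_\ep-\bG_{\ep'})\bD^*\big).
\end{equation}
Take $\ep'=0$, where $\bF_0=kF_0$. The operator $\mathcal T=\bG\bD^*-\bD^{-1}$ satisfies $\partial_{\bar\eta}\mathcal T=\ep^2\bG\eta^*\bG'$. So \eqref{der} and \eqref{quillen} give the formula for $\mathcal H$, with $\mathcal R$ the last term of \eqref{der}. By \eqref{sob},
$$\mathcal K(\xi,\bar\xi)\leq\ep^2\|\xi\bG\|_2\|\xi^*\bG'\|_2\leq C\ep^{-2}\|\xi\|_{L^2}^2.$$

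Since $\mathcal T=-\ep^2\bG\bG_1(\bD^{-1}+\bD^*)$, we have
$$\Tr((\bar\partial\varphi)\mathcal T)=-\ep^2\Tr(\varphi\bG\bG_1)+\ep^2\Tr(\varphi\bG'\bG'_1)-\ep^2\Tr((\bar\partial\varphi)\bG\bG_1\bD^*).$$
By \eqref{sob} and \eqref{gap}, this is bounded by $C\ep^2\|\bG\Lambda^{1/2}\|_2\|\bar\partial\varphi\|_{L^2}$. Hence $\mathcal R(\xi,\bar\eta)=\ip\xi{[\eta,\psi]}$ for a section $\psi$ with
$$\|\psi\|_{L^2}^2\leq C\ep^4\|\bG\Lambda^{1/2}\|_2^2\leq Cr\ep(1+\sigma_k).$$
Now \eqref{harm} gives $\|\mathcal R\|_2^2\leq Cr\|\psi\|_{L^2}^2$.

Finally, \eqref{first} and \eqref{sob} give $|d(\bF_\ep-\bF_1)|^2\leq C(\Tr\widehat\bG+r)$. We know that $|dF_1|\leq C\sqrt r$. At $\ep=1$, differentiating $h=\log\det(1+z^2G\alpha^*G'\alpha)$ gives $|dh|\leq Cr$.
\end{proof}

\begin{proposition}\label{local}
With $\delta_K=K^{-1}+\ep^c$, we have
$$\E\,\chi^4(\sigma_1-1)^2\leq C\delta_K^2,\qquad\E\,\chi^2\big(\sigma_2-1-Ch^2/K^2\big)_+\leq C\delta_K.$$
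Moreover,
\begin{equation}\label{sumrule}
\E\|J_K\|_2^2=1.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{hess}, the Hessian of $F_\ep$ in the direction $\kappa^{-1/2}\alpha\,\mathrm{Id}$ is $\|J_K\|_2^2-1$. Its average over each orbit of the Jacobian is zero. This proves \eqref{sumrule}.

Put $q_k=\tr\mathcal K/(k\kappa^2)$. We first compare $q_k$ with $\sigma_k^2$ on the support of $\chi$. By \eqref{harm}, replacing $\bG,\bG'$ by $\widehat\bG,\widehat\bG'$ changes $q_k$ by $O(\ep(1+\sigma_k))$. Expand these two operators in singular vectors, and take $\lambda=\ep^{1/4}$. If the singular value is at most $\lambda$, the components of the singular vector have bounded $[\,\cdot\,]_\lambda$, so \eqref{iso} applies. The other singular values contribute at most $Cr\lambda^{-2}$ to $\Tr\widehat\bG$, and for them we use \eqref{harm}. The result is
$$q_k=\frac{\ep^2}{k\kappa^2}\tr(\Sigma\Sigma')+O\big(\ep^c(1+\sigma_k^2)\big),$$
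where $\Sigma$ and $\Sigma'$ are the $k\times k$ matrices of traces of the blocks of $\widehat\bG$ and $\widehat\bG'$.

These two Hermitian matrices have the same trace. When $k=2$ they also have the same off-diagonal entries, because $\widehat\bG'=\bD\widehat\bG\bD^{-1}$ off $\Theta$ and $\bD$ commutes with $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. Their diagonal entries differ by $O(h/\ep^2+r)$. Using $4\tr(\Sigma\Sigma')=\|\Sigma+\Sigma'\|_2^2-\|\Sigma-\Sigma'\|_2^2$, and taking $\ep_1$ small, we get
\begin{equation}\label{compare}
|\sigma_1-1|\leq C(|q_1-1|+\ep^c),\qquad\sigma_2-1\leq C(|q_2-1|+\ep^c+h^2/K^2).
\end{equation}

Next we show that $q_k$ concentrates at $1$. On a K\"ahler manifold, integration by parts gives
$$\E\,\chi^4\big((\tr\mathcal H)^2-\|\mathcal H\|_2^2\big)\leq C\,\E\,\chi^3|d\chi|\,|d\bF_\ep|\,(|\tr\mathcal H|+\|\mathcal H\|_2),$$
with an absolute constant. Therefore
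$$\E\,\chi^4(\tr\mathcal H)^2\leq C\,\E\,\chi^4\|\mathcal H\|_2^2+C\,\E\,\chi^2|d\chi|^2|d\bF_\ep|^2.$$
We have $\tr\mathcal H=k\kappa^2(q_k-1)+\tr\mathcal R+O(1)$. Also $\|\mathcal K\|_2^2\leq C\ep^{-2}\tr\mathcal K$ and $|\tr\mathcal R|\leq Cr\|\mathcal R\|_2$. So Lemma \ref{hess} yields
$$\E\,\chi^4(q_k-1)^2\leq CK^{-2}\,\E\,\chi^4q_k+C\ep\,\E\,\chi^2(1+\sigma_k).$$
For $k=1$, this and \eqref{compare} imply $\E\chi^4(q_1-1)^2\leq C(K^{-2}+\ep)$, which proves the first assertion. By \eqref{sumrule} we have $\E h\leq\tau\leq K$, so \eqref{flow} gives $\E\chi^2\sigma_2\leq C$. The same bound then follows for $q_2$, and \eqref{compare} gives the second assertion.
\end{proof}

\subsection{The variation along the Jacobian}

Identity \eqref{sumrule} gives only the mean of $\|J_K\|_2^2$. We now show that this quantity is nearly deterministic, and that it is spread over many singular values.

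\begin{proposition}\label{spread}
For fixed $K\geq2$,
$$\limsup_{r\to\infty}\E\Big(\big|\|J_K\|_2^2-1\big|+\|J_K\|^2\Big)\leq CK^{-1/2}.$$
\end{proposition}

\begin{proof}
Put $f(K,\tau)=\min(1,h/\tau)$, which is nonincreasing in $\tau$. Put $\tau_K=K\delta_K^{1/2}$. This increases with $K$, and it is at most $K$ when $\ep$ is small.

We begin at $K_0=\kappa\ep_0$, with $\ep_0$ small and fixed. By \eqref{sob}, we can approximate $G$ and $G'$ in the norm $r^{-1/2}\|\cdot\|_2$, uniformly in $E$, by smoothing functions of $D^*D$ and $DD^*$ that have finite propagation. For the approximations, traces of products are finite linear combinations of the $\tr\rho(\gamma)$. By \eqref{weak}, for $l=1,2$ the bounded variables $r^{-1}\Tr(\kappa J_{K_0}^*J_{K_0})^l$ converge in probability to the $\Gamma$-traces of the corresponding operators on $\mathbb H$.

For $l=1$, \eqref{sumrule} shows that $\|J_{K_0}\|_2^2\to1$. On $\mathbb H$, the operator $\ep_0G'^{1/2}\alpha G^{1/2}$ has norm at most $C\ep_0^{-1/2}$, by Lemma \ref{plane}. So $\Tr(J_{K_0}^*J_{K_0})^2\leq C/K_0$ with probability tending to one. Since $\log(1+x)\geq x-x^2/2$, we obtain
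$$\liminf_r\E\,\chi^2f(K_0,\tau_{K_0})\geq1-C\ep_0^{c/2}.$$

We now lower $K$. Where $h<\tau$, we bound $\partial_Kh$ by \eqref{flow} and Proposition \ref{local}. Elsewhere $\partial_Kf=0$ almost everywhere. Thus
$$\E\,\chi^2\partial_Kf\leq C\big(\delta_K/\tau+\tau/K^2\big).$$
Integrate this over $[K,K']$, where $K\leq K'\leq2K$, with $\tau$ fixed at $\tau_K$. Using monotonicity in $\tau$, we get
$$\E\,\chi^2f(K,\tau_K)\geq\E\,\chi^2f(K',\tau_{K'})-C\delta_K^{1/2}.$$
Over the dyadic scales between $K$ and $K_0$, these errors sum to at most $C(K^{-1/2}+\ep_0^{c/2})$. Letting $\ep_0\to0$ gives
$$\liminf_r\E f(K,\tau_K)\geq1-CK^{-1/2}.$$

Both $1$ and $\|J_K\|_2^2$ dominate $f$, and both have mean one. This proves the estimate for $\|J_K\|_2^2$. For $x=\|J_K\|^2$, the inequality $\log(1+\tau x)\leq(1+\tau x)/2$ gives
$$x\leq2\big(x-\tau^{-1}\log(1+\tau x)\big)+\tau^{-1}\leq2(\|J_K\|_2^2-f)+\tau^{-1}.$$
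Take $\tau=\tau_K\geq\sqrt K$ to finish the proof.
\end{proof}

\section{Reduction to a finite matrix}\label{s4}

\subsection{A determinantal equation}

In this section we write $y_j=\kappa\mu_j$, and we use the same letters for limits in law. Proposition \ref{local} and \eqref{sob} give, for $1\leq K\leq\kappa$,
\begin{equation}\label{tail}
\big\|\chi^2\,\#\{j:y_j\leq K\}\big\|_{L^2(\M)}\leq CK,\qquad\Big\|\chi^2\sum_{K\leq y_j\leq\kappa}y_j^{-2}\Big\|_{L^2(\M)}\leq\frac CK.
\end{equation}
Fix any subsequence of ranks along which $(y_j)$ converges in law in $[0,\infty]^{\mathbb N}$. We will pass to further subsequences freely. By \eqref{tail} and Proposition \ref{local}, the limit satisfies
\begin{equation}\label{stieltjes}
\E\Big|\sum_j\frac K{y_j^2+K^2}-1\Big|\leq\frac CK.
\end{equation}
By Borel--Cantelli, this sum tends to $1$ almost surely along $K=n^2$. The same holds along all $K$, because $\sum(y_j^2+K^2)^{-1}$ is monotone. Karamata's Tauberian theorem now gives
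\begin{equation}\label{growth}
y_j/j\longrightarrow\pi/2\quad\text{almost surely}.
\end{equation}

Fix an integer $m$. Let $\mathbf s=(s_j)$ and $\mathbf t=(t_i)$ be Haar distributed orthonormal frames of the spaces spanned by the first $m$ right and left singular vectors of $D$. We regard them as isometries $\C^m\to H_\pm$. Put $b_p=\sqrt\kappa\,\alpha_p$, and define
$$\mathsf D(\zeta)=\kappa D+\sum_p\zeta_pb_p,\qquad\mathcal P(\zeta)=\begin{pmatrix}\mathsf D(\zeta)&-\mathbf t\\\mathbf s^*&0\end{pmatrix}.$$
Thus $\mathsf D(\zeta)$ is $\kappa$ times the Dirac operator of $E\otimes L_\zeta$. Where $\mathcal P(\zeta)$ is invertible, let $Y(\zeta)$ be the lower right $m\times m$ block of its inverse. The two-term complexes given by $\mathsf D(\zeta)$ and $Y(\zeta)$ are then holomorphically quasi-isomorphic. So $\widetilde\Theta_E$ is the divisor of $\det Y$ there. We have
$$Y(0)=A:=\mathbf t^*\kappa D\,\mathbf s,\qquad\partial_pY(0)=B_p:=\mathbf t^*b_p\,\mathbf s.$$

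In the next lemma, the words ``with high probability'' and the symbol $o$ refer to convergence in probability as $r\to\infty$ and then $m\to\infty$.

\begin{lemma}\label{linear}
Fix $R>0$. With high probability, $\mathcal P(\zeta)$ is invertible for $|\zeta|\leq R$, with inverse bounded in terms of $m$ only. Moreover,
$$\sup_{|\zeta|\leq R}\Big\|Y(\zeta)-A-\sum\zeta_pB_p\Big\|_2=o(m),\qquad\|B_p\|=o(m).$$
\end{lemma}

\begin{proof}
Let $W(\zeta)\subset H_+\oplus H_-$ be the graph of $\mathsf D(\zeta)/m$. Its derivative in $\zeta_p$ is an operator $W\to W^\perp$. It is unitarily equivalent to the operator $J_m$ formed with $E\otimes L_\zeta$ and $\alpha_p$, which we denote by $J_{m,p}(\zeta)$.

Near a point $\zeta_0$, write $W(\zeta)$ as the graph of a holomorphic operator $S(\zeta):W(\zeta_0)\to W(\zeta_0)^\perp$. Up to unitary factors,
\begin{equation}\label{chart}
J_{m,p}=(1+SS^*)^{-1/2}\,\partial_pS\,(1+S^*S)^{-1/2}.
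\end{equation}
Put $e=\sum_p\|J_{m,p}\|_2^2$. The measure on $\M$ is invariant under twisting. So Proposition \ref{spread} shows that on every fixed ball
\begin{equation}\label{energy}
\int\Big(|e-g|+\sum_p\|J_{m,p}\|^2\Big)=o(1).
\end{equation}

We make this uniform by Heinz's argument. By Lemma \ref{hess}, $e$ is the trace of the Levi form of the plurisubharmonic function $F_{m/\kappa}(E\otimes L_\zeta)+|\zeta|^2$. Fix a large ball $\mathbb B$ and a small $\varrho_0>0$. Lelong's monotonicity formula and \eqref{energy} show that, with high probability,
$$\int_{|\zeta-\zeta_0|<\varrho}e\leq C\varrho_0^2\varrho^{2g-2}\qquad(\zeta_0\in\mathbb B,\ \varrho\leq\varrho_0).$$
Let $d$ be the distance to $\partial\mathbb B$, and choose $\zeta_0$ maximizing $d\sqrt e$. Put $v=\sqrt{e(\zeta_0)}$ and $\varrho=1/(8v)$. Suppose that $\varrho\leq\min(d(\zeta_0)/2,\varrho_0)$. On the ball of radius $\varrho$ about $\zeta_0$ we then have $\sqrt e\leq2v$, and hence $\|S\|\leq1$ by \eqref{chart}. The function $\sum\|\partial_pS\|_2^2$ is subharmonic there and at most $4e$. The mean value inequality gives $v^2\leq C\varrho_0^2v^2$, which is impossible for small $\varrho_0$. So $e$ is bounded on compact subsets of $\mathbb B$, independently of $m$ and $r$.

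The charts $S$ are therefore defined, with $\|S\|\leq1$, on balls of a fixed radius. Since $\|\partial_pS\|^2$ is subharmonic, \eqref{energy} implies $\|J_{m,p}\|=o(1)$ locally uniformly.

Now use the chart centered at $0$. On $|\zeta|\leq2R$ we have $\|S\|=o(1)$. The function $\sum\|\partial_pS\|_2^2$ has mean $g+o(1)$ on this ball, and value $g+o(1)$ at its center. Orthogonality of the terms of the Taylor series gives
$$\sup_{|\zeta|\leq R}\Big\|S(\zeta)-\sum\zeta_p\partial_pS(0)\Big\|_2=o(1).$$

Let $\pi_\pm$ be the projections onto $H_\pm$. Parametrize $W(\zeta)$ by $w+S(\zeta)w$, and rescale by $m$. Then $\mathcal P(\zeta)$ becomes the operator
$$(w,u)\longmapsto\big(\pi_-(w+Sw)-\mathbf tu,\ \mathbf s^*\pi_+(w+Sw)\big)$$
on $W(0)\oplus\C^m$, and $Y/m$ is a block of its inverse. By \eqref{growth}, $m\leq y_{m+1}\leq2m$ with high probability. In the singular bases one then sees that, for $S=0$, the inverse is bounded by an absolute constant. The Neumann series in $S$ converges, and its nonlinear terms have Hilbert--Schmidt norm $O(\|S\|\,\|S\|_2)=o(1)$. All the assertions follow.
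\end{proof}

\subsection{The law of the constant term}

Fix $m$ and $R\geq0$. Put
$$Z=Y-A,\qquad\mathsf n=\sup_{|\zeta|\leq R}\|\mathcal P(\zeta)^{-1}-\diag(0,A)\|\in[0,\infty].$$
By Montel's theorem we may assume that $(y,A,\mathsf n,Z/(1+\mathsf n))$ converges in law as $r\to\infty$. The last entry is taken to be zero if $\mathsf n=\infty$.

\begin{proposition}\label{gibbs}
In the limit, condition on $(y_l)_{l>m}$, on $\mathsf n<\infty$, and on $Z$. The restriction of the conditional law of $A$ to the ball $\|A\|<y_{m+1}$ is a multiple of
$$w(A)\,dA,\qquad w(A)=\prod_{l>m}\det(1-A^*A/y_l^2)^2.$$
\end{proposition}

\begin{proof}
Let $\Psi$ be a smooth function of $A$, of $\mathsf n$, and of finitely many of the $y_l$ with $l>m$ and of the Taylor coefficients of $Z$. Assume it has compact support in the region $\|A\|<y_{m+1}$. We work on the support of $\chi\Psi$, and constants may depend on $\Psi$. Put $\lambda=r^{-1/4}$.

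The pairs of frames, modulo the scalar automorphisms of $E$, form a principal bundle over $\{y_m<y_{m+1}\}\subset\M$. Orthogonal projection defines a connection on it. Fix an $m\times m$ matrix $\mathsf C$, and put
$$\xi_0=\sum_{i,j}\mathsf C_{ij}\,t_i\otimes s_j^*,\qquad\xi=P\xi_0.$$
Let $v$ be the horizontal real vector field with $\kappa\dot D=\xi$. By \eqref{harm}, $\xi$ is bounded in $L^\infty$, and so $v\chi=O(r^{-3/4})$. By \eqref{iso},
\begin{equation}\label{action}
|\ip{(\xi-\mathbf t\mathsf C\mathbf s^*)s}{t}|\leq Cr^{-c}[s]_\lambda[t]_\lambda.
\end{equation}
Changing the frames only changes $\mathsf C$. We may therefore compute at a point where they are part of singular bases, with $Ds_j=\mu_jt_j$.

\emph{The action of $v$.} Along a harmonic form $\eta$, first order perturbation theory gives
\begin{equation}\label{frames}
\dot s_j=\sum_{l>m}\frac{\mu_l\ip{\eta s_j}{t_l}+\mu_j\ip{t_j}{\eta s_l}}{\mu_j^2-\mu_l^2}\,s_l.
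\end{equation}
The formula for $\dot t_i$ is obtained by passing to adjoints. Take $\eta=\xi/\kappa$. The terms with $\mu_l\leq\lambda$ have total norm $O(r^{-c})$, by \eqref{action}. The others have total norm $O(1/\kappa\lambda)$. Thus $v\mathbf s$ and $v\mathbf t$ tend to zero uniformly.

Let $|\zeta|\leq R$. The spinor components of $\mathcal P(\zeta)^{-1}$ and of its adjoint, applied to unit vectors, have bounded $[\,\cdot\,]_\lambda$. Indeed, $\mathsf n$ is bounded and $\|b_p\|\leq C\sqrt\kappa$. So \eqref{action} gives
$$v(\mathcal P^{-1})=-\mathcal P^{-1}\begin{pmatrix}\mathbf t\mathsf C\mathbf s^*&0\\0&0\end{pmatrix}\mathcal P^{-1}+o(1)=\begin{pmatrix}0&0\\0&\mathsf C\end{pmatrix}+o(1),$$
uniformly as $r\to\infty$. It follows that $vA\to\mathsf C$, while $vZ$ and $v\mathsf n$ tend to zero. Also $vy_l\to0$ for the relevant $l>m$, since the $y_l^{-1}$ are the singular values of the upper left block of $\mathcal P(0)^{-1}$. Hence $v\Psi=\partial_{\mathsf C}\Psi+o(1)$, where $\partial_{\mathsf C}$ is the real derivative in $A$ in the direction $\mathsf C$.

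\emph{The divergence of $v$.} It equals $2\,\mathrm{Re}\sum_a(\nabla_{\bar e_a}\beta)(e_a)$, where $\beta(\eta)=\kappa^{-1}\ip\eta{\xi_0}$. We apply \eqref{der}. Summed over $a$, its second term is $\kappa^{-1}\ip{\bar\partial\varphi}{(1-P)\xi_0}$, with $\|\bar\partial\varphi\|_{L^2}\leq Cr^{3/2}$ by \eqref{harm} and \eqref{gap}. By \eqref{proj}, used with the parameter $r^{-1}$, this term is $O(r^{-1/2})$. By \eqref{frames}, the first term is
$$\frac1\kappa\sum_{i,j}\overline{\mathsf C}_{ij}\sum_{l>m}\sum_a\left(\frac{\mu_j\ip{e_as_l}{t_i}\overline{\ip{e_as_l}{t_j}}}{\mu_j^2-\mu_l^2}+\frac{\mu_i\ip{e_as_j}{t_l}\overline{\ip{e_as_i}{t_l}}}{\mu_i^2-\mu_l^2}\right).$$
By the last estimate in \eqref{harm}, the terms with $\mu_l>\lambda$ contribute $O(r^{-1}\lambda^{-2})$. To the others we apply \eqref{iso}. We obtain
$$\operatorname{div}v=\sum_{j\leq m}\ \sum_{l>m,\ \mu_l\leq\lambda}\frac{4y_j\,\mathrm{Re}\,\mathsf C_{jj}}{y_j^2-y_l^2}+O\Big(r^{-c}\Big(1+\sum_{l>m,\ y_l\leq\kappa}y_l^{-2}\Big)\Big).$$
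The main term is $\partial_{\mathsf C}\log w$, with the product truncated at $\mu_l\leq\lambda$.

The compactly supported Lipschitz field $\chi^2\Psi v$ has divergence of integral zero. By \eqref{tail}, the sums above are uniformly integrable and have uniformly small tails. So in the limit
$$\E\big(\partial_{\mathsf C}\Psi+\Psi\,\partial_{\mathsf C}\log w\big)=0.$$
This holds for all $\mathsf C$ and $\Psi$. Hence the conditional law of $A$, divided by $w$, has vanishing derivatives on the ball.
\end{proof}

\begin{theorem}\label{bessel}
The sequence $(4\kappa^2\mu_j^2)_j$ converges in law to the ordered points of the Bessel process of order zero.
\end{theorem}

\begin{proof}
Take $R=0$ in Proposition \ref{gibbs}. On the event $y_m<y_{m+1}$, the numbers $y_1,\dots,y_m$ are almost surely positive and distinct. By \eqref{growth} this event occurs for infinitely many $m$. So all the $y_j$ are positive and distinct.

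Put $x_j=4y_j^2$. Given $(x_l)_{l>m}$, the first $m$ points have density proportional to
$$\prod_{i<j\leq m}(x_i-x_j)^2\prod_{i\leq m<l}(1-x_i/x_l)^2\qquad\text{on }[0,x_{m+1}]^m.$$
Molag and Stevens \cite{MS} prove the following for any strictly increasing positive sequence with $x_j/j^2\to\pi^2$. Consider the orthogonal polynomial ensemble on $[0,b]$ with $\#\{j:x_j\leq b\}$ points and weight $\prod_{x_l>b}(1-x/x_l)^2$. As $b\to\infty$, its kernel converges to the Bessel kernel of order zero, locally uniformly on $(0,\infty)^2$.

Letting $b\uparrow x_{m+1}$, we see that our conditional laws converge almost surely to the Bessel process as $m\to\infty$. Taking expectations identifies the law of $(x_j)$. The subsequence of ranks was arbitrary, so the theorem follows.
\end{proof}

\section{The limit of the theta divisor}

\begin{theorem}\label{main}
The divisor $\widetilde\Theta_E$ converges in law to the divisor of $\Xi$. Its restriction to a fixed complex affine line converges in law to the Ginibre process.
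\end{theorem}

The proof uses a lemma on finite matrices.

\begin{lemma}\label{haar}
For each $m$, take random positive numbers $y^{(m)}_1,\dots,y^{(m)}_m$ and a random holomorphic $m\times m$ matrix $Z(\zeta)$ on $|\zeta|<R$, with $Z(0)=0$. Assume that $y^{(m)}$ converges in law to the sequence $y$ in \eqref{Xi}, and that $\max_jj/y_j^{(m)}$ is tight. Assume also that, in probability,
$$\sup_\zeta\Big\|Z-\sum\zeta_pB_p\Big\|_2=o(m),\quad\|B_p\|=o(m),\quad m^{-2}\tr(B_pB_q^*)\to\delta_{pq}.$$
Let $U,V$ be Haar unitaries, independent of each other and of these data. Then $\det(1+\diag(y^{(m)})^{-1}UZV)$ converges in law to $\Xi$, locally uniformly.
\end{lemma}

\begin{proof}
Expand the determinant in principal minors, and condition on everything except $U$ and $V$. Distinct principal minors of $UZV$ are orthogonal, by invariance under diagonal phases. If $|I|=k$, then with probability tending to one
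$$\E_{U,V}|\det(UZV)_I|^2=\binom mk^{-2}\big\|\textstyle\bigwedge^kZ\big\|_2^2\leq C^kk!,$$
where $C$ depends on $R$. We also have $\sum_{|I|=k}\prod_{i\in I}i^{-2}=\pi^{2k}/(2k+1)!$. So, where $\max j/y_j^{(m)}$ is bounded, the terms with $I\not\subset\{1,\dots,l\}$ have uniformly small sum in $L^2$ when $l$ is large. The mean value inequality makes this locally uniform in $\zeta$. The same estimate shows that the series \eqref{Xi} converges.

It remains to treat a fixed $l\times l$ corner. The nonlinear part of $Z$ contributes $o(1)$ to it. Up to $l\times l$ factors tending to the identity, the first $l$ rows of $U$ and columns of $V$ are $u_i/\sqrt m$ and $v_j/\sqrt m$, with independent standard Gaussian vectors $u_i,v_j$. Given the $v_j$, the numbers $u_iB_pv_j/m$ are Gaussian with covariances $\delta_{ii'}m^{-2}\ip{B_pv_j}{B_qv_{j'}}$. These tend to $\delta_{ii'}\delta_{jj'}\delta_{pq}$, because $\|B_q^*B_p\|_2=o(m^2)$.
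\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $R$, and let $r\to\infty$ along a subsequence for which the limits of Section \ref{s4} exist for all $m$. By Lemma \ref{linear}, the event $\Omega_m=\{\mathsf n<\infty\}$ has probability tending to one as $m\to\infty$. On this event, the divisor on $|\zeta|<R$ converges to that of $\det(A+Z)$.

The limiting $y_j$ are positive and distinct, and the density in Proposition \ref{gibbs} is invariant under left and right multiplication by unitaries. So on $\Omega_m$ we can write $A=U^*\diag(y_1,\dots,y_m)V^*$, with Haar unitaries $U,V$ independent of $(y,Z)$. The divisor is therefore the one in Lemma \ref{haar}. By \eqref{growth} and Lemma \ref{linear}, only the hypothesis on $\tr(B_pB_q^*)$ needs to be checked. By polarization, it suffices to show that $\|B\|_2/m\to1$ for the matrix $B$ attached to any unit form $\alpha$.

Return to finite $r$. Let $b_{ij}$ be the entries of $\sqrt\kappa\,\alpha$ in the singular bases. Then
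$$\|J_K\|_2^2=\sum_{i,j}\omega_K(y_i,y_j)|b_{ij}|^2,\qquad\omega_K(x,y)=\frac{K^2}{(x^2+K^2)(y^2+K^2)}.$$
The terms with $i,j\leq m$ add up to
$$Q_K=K^2\tr\big(B^*(AA^*+K^2)^{-1}B(A^*A+K^2)^{-1}\big).$$
For $y\geq m\geq K$, we have $\omega_K\leq2\big(K^2/m^2+K^2/(x^2+K^2)\big)\omega_m$. So if $y_{m+1}\geq m$, then for every $L>0$,
$$0\leq\|J_K\|_2^2-Q_K\leq C\,\#\{j:y_j\leq L\}\,\|J_m\|^2+C\Big(\frac{K^2}{m^2}+\frac{K^2}{L^2}\Big)\|J_m\|_2^2.$$
By Proposition \ref{spread}, the right side tends to zero in probability when $r$, $m$ and $L$ tend to infinity in this order. The same proposition and Fatou's lemma then show that the limit variables satisfy
$$\limsup_{m\to\infty}\E\,1_{\Omega_m}|Q_K-1|\leq CK^{-1/2}.$$
On the other hand,
$$\E_{U,V}Q_K=\frac{\|B\|_2^2}{m^2}\Big(\sum_{j\leq m}\frac K{y_j^2+K^2}\Big)^2.$$
Apply Jensen's inequality and \eqref{stieltjes}, and let $K\to\infty$. This gives $\|B\|_2/m\to1$ in probability.

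Lemma \ref{haar} now proves the first assertion. Since $\Xi(0)=1$, it also gives convergence on each line through the origin, to the zeros of the one-variable version of $\Xi$. Other lines reduce to this case by invariance under twisting.

To identify these zeros, apply Lemma \ref{haar} to $\sqrt m\,(A_0+\zeta)$, where $A_0$ is a standard complex Gaussian $m\times m$ matrix. Here $B_1=\sqrt m\,\mathrm{Id}$. The convergence of the singular values is the classical hard edge limit, and the tightness hypothesis follows from \cite{Sz}. The zeros are the eigenvalues of $-A_0$, which converge to the Ginibre process \cite{Gi}.
\end{proof}

\begin{corollary}\label{conn}
The variable $\kappa^{-2}|\partial\log\|\theta\|^2|^2$ converges in law to $\sum_jy_j^{-2}$.
\end{corollary}

\begin{proof}
Recall that $|\partial F_1|\leq C\sqrt r$. By \eqref{first},
$$\partial(F_0-F_1)(\xi)=\sum_j\frac{\ip{\xi s_j}{t_j}}{\mu_j(1+\mu_j^2)}.$$
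By \eqref{iso}, the first $m$ functionals $\xi\mapsto\ip{\xi s_j}{t_j}$ are asymptotically orthonormal. By \eqref{sob}, the sum over $j>m$ has squared norm at most $C\sum_{j>m,\,\mu_j\leq1}\mu_j^{-2}+Cr$. Now use \eqref{tail} and Theorem \ref{bessel}.
\end{proof}

\section{Varying the Riemann surface}

Keep $\rho$ and the spin structure fixed, and let $X$ run over Teichm\"uller space. Then $F_0$ becomes a function of $X$, almost surely not identically $-\infty$. The curvature theorem for Quillen metrics \cite{BGS}, Wolpert's formula \cite{Wo} and the Poincar\'e--Lelong formula give
\begin{equation}\label{PL}
\frac i{2\pi}\partial\bar\partial F_0=[\Theta_\rho]-\frac r{24}\,\omega_{WP}.
\end{equation}

\begin{proposition}\label{family}
The currents $r^{-1}[\Theta_\rho]$ converge in probability to $\omega_{WP}/24$.
\end{proposition}

\begin{proof}
The law of $\rho$ does not depend on $X$, because the K\"ahler form of $\M$ is Goldman's symplectic form \cite{Go}. So the preceding results apply at every point of Teichm\"uller space. By the definition of $\sigma_1$,
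$$F_0=F_1-\frac{\partial F_\ep}{\partial(\ep^2)}\Big|_{\ep=1}-2\kappa\int_0^1\sigma_1\,d\ep.$$
Since $\sigma_1\geq0$, formula \eqref{selberg} gives $F_0\leq Cr$, locally uniformly in $X$.

Fix $X$. By \eqref{selberg} and \eqref{weak}, the first two terms divided by $r$ converge in probability to constants that depend only on $g$. The same is true of $\int_{\ep_0}^1\sigma_1\,d\ep$ for fixed $\ep_0>0$, by the convergence to $\Gamma$-traces used in Proposition \ref{spread}. On $\{\chi=1\}$, the integral over $[1/\kappa,\ep_0]$ has mean $O(\ep_0)$, by Proposition \ref{local}. Finally,
$$2\kappa\int_0^{1/\kappa}\sigma_1\,d\ep\leq\sum_{\mu_j\leq1}\log\big(1+(\kappa\mu_j)^{-2}\big)+C,$$
and the right side is tight by \eqref{tail} and Theorem \ref{bessel}. So $F_0/r$ converges in probability to a constant independent of $X$.

By Fubini's theorem, $F_0/r$ converges to this constant locally in measure, in probability. By \eqref{PL}, these functions become plurisubharmonic after adding a fixed local potential. They are also uniformly bounded above. The compactness theorem for plurisubharmonic functions therefore gives convergence in $L^1_{\mathrm{loc}}$. Applying \eqref{PL} completes the proof.
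\end{proof}

\end{document}
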